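\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cre}{cr}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spf}{\mathrm{Sp}^{\mathrm{fin}}}
\newcommand{\Sf}{\mathcal{S}_*^{\mathrm{fin}}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
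\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}

\usepackage{hyperref}

\begin{document}

\title[Calculus of functors and finite spectra]{Calculus of functors and finite spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the homotopy functors from finite spectra to finite spectra which have subexponential growth. No excision or colimit condition is assumed. Every such functor is polynomial in the sense of Goodwillie, its Taylor tower splits, and its $k$-th derivative is a retract of a finite free $\Sigma_k$-spectrum. Thus it is built from smash powers by cofibers and retracts. In particular, finite spectra have no symmetric or exterior square. Along the way we show that a functor of spectra with finite or $K(h)$-local values is $n$-excisive as soon as its $(n+1)$-st cross effect vanishes. For functors of spaces the same holds after double suspension.
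\end{abstract}

\maketitle

\section{Introduction}

Goodwillie's calculus studies a homotopy functor through its polynomial, or $n$-excisive, approximations. Polynomial functors with values in spectra are by now well understood. A finitary homogeneous functor is given by a spectrum with $\Sigma_n$-action \cite{Goo}, a statement which Biedermann, Chorny and R\"ondigs \cite{BCR} raised to a Quillen equivalence. The ways of gluing homogeneous layers were described by Arone and Ching \cite{AC1,AC2}, and in terms of spectral Mackey functors by Glasman \cite{Gla} and by Barthel, Hilman and Konovalov \cite{BHK}. All of these classifications start from a functor which is known to be polynomial, and they allow its values to be arbitrarily large. They do not say how to recognize a polynomial functor, or which polynomial functors are finite constructions.

This paper answers both questions for finite spectra. Let $F$ be any homotopy functor from finite spectra to finite spectra. We prove that one of two things happens. Either there is an $X$ such that the number of cells of $F(X^{\vee m})$ grows exponentially in $m$, with upper growth rate at least $2$, or there is a natural equivalence
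\[
F(X)\simeq \bigvee_{k=0}^{n}\,(A_k\wedge X^{\wedge k})_{h\Sigma_k},
\]
in which each $A_k$ is a retract of a spectrum with finitely many free $\Sigma_k$-cells. So a bound on size alone forces excision, the splitting of the Taylor tower, and the freeness of the derivatives. The statement resembles P\'olya's theorem that an integer-valued entire function of exponential type less than $\log 2$ is a polynomial \cite{Pol}. It is special to the sphere spectrum. For perfect complexes of abelian groups, truncation is additive but not excisive, and the derived symmetric square is polynomial but not of the above form.

Section~\ref{prelim} collects the results that we quote. In Sections~\ref{negligible} and~\ref{excision} we compare the two standard notions of polynomial functor, namely vanishing of cross effects \cite{EM,JM} and excision. They are known to agree for functors which commute with geometric realizations \cite{MO,BJM}, and finite realizations are enough in the stable case \cite{BGMN}. We show that this hypothesis can be dropped when the values of the functor receive no maps from Eilenberg--Mac~Lane spectra, and also when the values are finite. The proof combines a vanishing lemma in the style of Pirashvili \cite{Pir} with a theorem of Lin and Margolis. It uses no finitary assumption, so it applies to the small homotopy functors of \cite{BCR}. In Section~\ref{growth} we deduce that subexponential growth implies excision.

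Section~\ref{actions} contains two results on finite spectra with a group action. The first detects freeness on subgroups of prime order. It rests on theorems of Serre and Chouinard, and on the invariance of annihilators under Steenrod operations which Carlsson \cite{Car} applied to Steenrod's problem on equivariant Moore spaces. The second shows that the norm map of a $\Sigma_p$-action factors through a finite spectrum only if the action is free at the prime $p$. The classification is proved in Section~\ref{classification}, where it is also extended to other stable source categories. It was known that free derivatives force the Taylor tower to split \cite[Prop.~5.21]{AC1}; what is new here is that finite values force the derivatives to be free.

In Section~\ref{operations} we show that the Euler characteristic of $F(X)$ is a polynomial in that of $X$ with integer coefficients, which excludes symmetric and exterior squares. We also determine the possible tensor products of monoidal structures of subexponential growth. Functors of exponential growth are not classified here. For functors of finite complexes we obtain excision only after suspension, and an example shows that some such restriction is needed. \\

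We use the language of $\infty$-categories \cite{HA}. Thus all functors are homotopy functors, and all limits and colimits are homotopy limits and colimits. We write $\Sp$ for spectra, $\Spf$ for finite spectra, $\Sf$ for finite pointed complexes, and $\bS$ for the sphere spectrum. A retract of a finite spectrum is finite. The space of maps between two objects is $\map(X,Y)$, and $\Nat(F,G)$ is the spectrum of natural transformations between spectrum-valued functors. A $G$-spectrum is a functor $BG\to\Sp$.

\section{Preliminaries on cross effects}\label{prelim}

Let $\cA$ be a pointed category with finite coproducts, written as wedges. A functor on $\cA$ is \emph{reduced} if its value at $*$ is contractible.

\begin{definition}
The $k$-th \emph{cross effect} $\cre_kF(Z_1,\dots,Z_k)$ of $F\colon\cA\to\Sp$ is the total fiber of the cube of collapse maps
\[
T\longmapsto F\Bigl(\bigvee_{i\notin T}Z_i\Bigr),\qquad T\subseteq\{1,\dots,k\}.
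\]
The functor $F$ has \emph{degree at most $n$} if $\cre_{n+1}F\simeq 0$.
\end{definition}

Cross effects are reduced in each variable, and there is a natural splitting
\begin{equation}\label{split}
F(Z_1\vee\dots\vee Z_m)\simeq\bigvee_{T\subseteq\{1,\dots,m\}}\cre_{|T|}F\bigl((Z_i)_{i\in T}\bigr).
\end{equation}
If $F$ has degree at most $n$, then $\cre_kF\simeq0$ for all $k>n$, and $\cre_nF$ has degree at most $1$ in each variable.

A functor is \emph{$n$-excisive} if it takes strongly cocartesian $(n+1)$-cubes to cartesian cubes. For a $\Sigma_k$-spectrum $A$ and a finite spectrum $X$ put
\[
\lambda_kA(X)=(A\wedge X^{\wedge k})_{h\Sigma_k}.
\]
We use the following results of Goodwillie \cite{Goo}; see \cite[\S6.1]{HA} for this generality.

\begin{theorem}[Goodwillie]\label{goodwillie}
Let $\cC$ be a small pointed category with finite colimits, and let $F\colon\cC\to\Sp$ be $n$-excisive, with $n\ge1$.
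\begin{enumerate}
\item The functor $F$ has degree at most $n$. The symmetric functor $\cre_nF$ is $1$-excisive in each variable, and the fold map induces a fiber sequence
\[
\cre_nF(X,\dots,X)_{h\Sigma_n}\to F(X)\to P_{n-1}F(X).
\]
\item For $\cC=\Spf$, the functor $\lambda_k$ is an equivalence from $\Sigma_k$-spectra to $k$-homogeneous functors. The $k$-th layer of the Taylor tower of $F$ is $\lambda_k\partial_kF$, where the derivative $\partial_k$ is an exact functor of $F$. The top derivative is $\partial_nF\simeq\cre_nF(\bS,\dots,\bS)$.
\end{enumerate}
\end{theorem}

The next theorem is due to McCarthy \cite{McC}, in the form given by Kuhn \cite[Prop.~1.9]{Kuhn}.

\begin{theorem}[McCarthy, Kuhn]\label{square}
If $F\colon\Spf\to\Sp$ is $n$-excisive, there is a natural pullback square
\[
\xymatrix{F(X)\ar[r]\ar[d]&(\partial_nF\wedge X^{\wedge n})^{h\Sigma_n}\ar[d]\\
P_{n-1}F(X)\ar[r]&(\partial_nF\wedge X^{\wedge n})^{t\Sigma_n}}
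\]
whose right-hand map is the canonical map to the Tate spectrum.
\end{theorem}

Taking vertical fibers at $X=\bS$, we see that the norm map $(\partial_nF)_{h\Sigma_n}\to(\partial_nF)^{h\Sigma_n}$ factors through $F(\bS)$.

Call a spectrum $E$ \emph{$H\Z$-null} if $[H\Z,E]_*=0$. For $h\ge1$, all $K(h)$-local and all $T(h)$-local spectra are $H\Z$-null, because $H\Z$ is acyclic for these theories. Finite spectra enter through the following result \cite{Lin,Mar}.

\begin{theorem}[Lin, Margolis]\label{lin}
If $E$ is a finite spectrum and $p$ is a prime, then $[H\F_p,E]_*=0$. Equivalently, $E/p$ is $H\Z$-null.
\end{theorem}

\section{Negligible functors}\label{negligible}

In this section $\cA$ is a small pointed category with finite coproducts. Smash products of functors $\cA\to\Sp$ are formed objectwise. We isolate a class of functors which admit no maps to the functors we want to study.

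\begin{definition}
Let $\cN_n$ be the smallest class of functors $\cA\to\Sp$ which is closed under colimits and desuspension and contains
\begin{enumerate}
\item all functors $T_0\wedge\dots\wedge T_n$ with each $T_i$ reduced, and
\item all functors $H\Z\wedge T$.
\end{enumerate}
Its members are called \emph{$n$-negligible}.
\end{definition}

The class $\cN_n$ is closed under extensions and retracts. Inspection of the generators shows that it is closed under smashing with an arbitrary functor, and that smashing with a reduced functor takes $\cN_{n-1}$ into $\cN_n$.

\begin{lemma}\label{vanishing}
Let $F\colon\cA\to\Sp$ have degree at most $n$.
\begin{enumerate}
\item If $T_0,\dots,T_n$ are reduced, then $\Nat(T_0\wedge\dots\wedge T_n,F)\simeq0$.
\item If the values of $F$ are $H\Z$-null, then $\Nat(N,F)\simeq0$ for all $N\in\cN_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $B(Z_0,\dots,Z_n)=T_0(Z_0)\wedge\dots\wedge T_n(Z_n)$. The wedge $\vee\colon\cA^{n+1}\to\cA$ is left adjoint to the diagonal, so
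\[
\Nat(T_0\wedge\dots\wedge T_n,F)\simeq\Nat(B,F\circ\vee).
\]
Since $\cre_{n+1}F\simeq0$, the splitting \eqref{split} writes $F\circ\vee$ as a finite wedge of functors $C$, each of which is independent of some variable $Z_i$. As $*$ is terminal, $\Nat(B,C)\simeq\Nat(B|_{Z_i=*},C|_{Z_i=*})$, and $B|_{Z_i=*}\simeq0$. This proves (1).

For (2), it remains to consider $N=H\Z\wedge T$. A map $N\to F$ is a map from $T$ to the objectwise function spectrum from $H\Z$ to $F$, which is zero.
\end{proof}

By a \emph{group} we mean a grouplike $E_1$-space. The next lemma is a form of Nakayama's lemma.

\begin{lemma}\label{nakayama}
Let $G$ be a reduced functor from $\cA$ to groups, and let $M\colon\cA\to\Sp$ be a functor with a $G$-action. If $M_{hG}\in\cN_n$, then $M\in\cN_n$.
\end{lemma}

\begin{proof}
Let $R=\Sigma^\infty_+G$, and let $I$ be the fiber of the augmentation $R\to\bS$. It is a reduced functor and an $R$-bimodule. Put $M_0=M$ and $M_{j+1}=I\wedge_RM_j$. There are equivariant fiber sequences
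\[
M_{j+1}\to M_j\to(M_j)_{hG},
\]
with trivial action on the last term. The homotopy orbits of that term are $\Sigma^\infty_+BG\wedge(M_j)_{hG}$. By induction, all $(M_j)_{hG}$ lie in $\cN_n$. It therefore suffices to show that $M_{n+1}\in\cN_n$. Now $M_{j+1}$ is the realization of the bar construction $I\wedge R^{\wedge\bullet}\wedge M_j$. Hence $M_{n+1}$ is an iterated colimit of functors of the form $I^{\wedge(n+1)}\wedge T$, and these are $n$-negligible.
\end{proof}

\begin{lemma}\label{abelian}
Let $\pi$ be a reduced functor from $\cA$ to discrete abelian groups, regarded as pointed sets. Then $\Sigma^\infty\pi\in\cN_n$ for all $n$.
\end{lemma}

\begin{proof}
We show by induction on $n$ that $E_k=\Sigma^\infty K(\pi,k)$ lies in $\cN_n$ for all $k\ge0$. This is clear for $n=0$, since $E_k$ is reduced. If all $E_k$ lie in $\cN_{n-1}$, then $E_k^{\wedge q}\in\cN_n$ for $q\ge2$. The bar filtration of $K(\pi,k+1)$ shows that the cofiber of $\Sigma E_k\to E_{k+1}$ is filtered with quotients $\Sigma^qE_k^{\wedge q}$, $q\ge2$. So this cofiber is in $\cN_n$, and so is the cofiber of
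\[
E_k\to\colim_j\Sigma^{-j}E_{k+j}\simeq\Sigma^kH\pi.
\]
Finally $H\pi$ is a retract of $H\Z\wedge H\pi$, hence is in $\cN_n$.
\end{proof}

\begin{corollary}\label{kernel}
Let $W$ be a reduced functor from $\cA$ to groups, and let $\varphi\colon W\to\pi$ be a natural homomorphism to discrete abelian groups. Let $W'\subseteq W$ be the union of the components in the kernel of $\varphi$. Then the cofiber of $\Sigma^\infty_+W'\to\Sigma^\infty_+W$ lies in $\cN_n$ for all $n$.
\end{corollary}

\begin{proof}
The group $W'$ acts on this cofiber by translation, with homotopy orbits $\Sigma^\infty(\operatorname{im}\varphi)$. Apply Lemmas~\ref{abelian} and~\ref{nakayama}.
\end{proof}

\section{Degree and excision}\label{excision}

We first prove a statement about a single cube. In Section~\ref{growth} it will be applied to functors whose degree is known to be finite only on a subcategory.

\begin{proposition}\label{cube}
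Let $\cC$ be a pointed category with finite colimits, and let $S\mapsto Y_S$ be a strongly cocartesian $(n+1)$-cube in $\cC$. Let $\cA\subseteq\cC$ be a small full subcategory which is closed under finite wedges and contains all $\Sigma^2Y_S$. Let $F\colon\cA\to\Sp$ have degree at most $n$, and suppose that its values are all $H\Z$-null or all finite. Then the cube $S\mapsto F(\Sigma^2Y_S)$ is cartesian.
\end{proposition}

\begin{proof}
Suppose first that the values are $H\Z$-null. For $Z\in\cA$ put
\[
W_S(Z)=\map(\Sigma^2Y_S,Z)\simeq\Omega^2\map(Y_S,Z).
\]
This is a strongly cartesian cube of reduced group-valued functors, with terminal vertex $W_\emptyset$. By the Yoneda lemma, the total fiber of $F(\Sigma^2Y_\bullet)$ is $\Nat(N,F)$, where $N$ is the total cofiber of $\Sigma^\infty_+W_\bullet$. By Lemma~\ref{vanishing} it suffices to show that $N\in\cN_n$.

The group $\pi=\pi_0W_\emptyset$ is abelian. Let $W'_S$ be the kernel of $W_S\to\pi$. By Corollary~\ref{kernel}, we may replace $N$ by the total cofiber $N'$ of $\Sigma^\infty_+W'_\bullet$. The cube $W'_\bullet$ is again strongly cartesian, and now $W'_\emptyset$ is connected. Put $G=\Omega W'_\emptyset$, and let $\Phi_i$ be the fiber of $W'_{\{i\}}\to W'_\emptyset$, for $0\le i\le n$. Then $W'_S\simeq(\prod_{i\in S}\Phi_i)_{hG}$, naturally in $S$ and $Z$. Hence
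\[
N'\simeq\Bigl(\bigwedge_{i=0}^n\cofib(\Sigma^\infty_+\Phi_i\to\bS)\Bigr)_{hG}.
\]
Each of the $n+1$ factors is reduced. Writing the homotopy orbits as a bar construction, we conclude that $N'\in\cN_n$.

Suppose now that the values of $F$ are finite. By Theorem~\ref{lin}, the first case applies to $F/p$ for every prime $p$. So the total fiber of $F(\Sigma^2Y_\bullet)$ is a finite spectrum which vanishes modulo every prime, and it is zero.
\end{proof}

\begin{theorem}\label{degree-excision}
Let $\cC$ be a pointed category with finite colimits, not necessarily small. Let $F\colon\cC\to\Sp$ have degree at most $n$, and suppose that its values are all $H\Z$-null or all finite. Then $F\circ\Sigma^2$ is $n$-excisive. If $\cC$ is stable, then $F$ is $n$-excisive.
\end{theorem}

\begin{proof}
Given a cube, apply Proposition~\ref{cube} to the category of finite wedges of the objects $\Sigma^2Y_S$. If $\cC$ is stable, then $\Sigma^2$ is an equivalence.
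\end{proof}

In particular, an arbitrary functor from spectra to $K(h)$-local or $T(h)$-local spectra, $h\ge1$, is $n$-excisive if and only if it has degree at most $n$.

\begin{remark}\label{needed}
For functors of spaces the suspension cannot be omitted, even on simply connected finite complexes. Let $K(Z)$ be the set of classes $a\in H_2(Z;\F_2)$ such that $a\otimes a$ lies in the image of the component
\[
H_4(Z;\F_2)\to H_2(Z;\F_2)\otimes H_2(Z;\F_2)
\]
of the diagonal. It is a finite set, pointed by $0$. If $(a,a')\in K(Z\vee Z')$, then $a\otimes a'=0$. It follows that $K(Z\vee Z')=K(Z)\vee K(Z')$. So $F=\Sigma^\infty K$ has degree $1$ and finite values. It vanishes on suspensions, and therefore $P_nF\simeq0$ for all $n$. But $F(\mathbb{C}P^2)\simeq\bS$.
\end{remark}

\section{Functors of subexponential growth}\label{growth}

For a finite spectrum $E$ put $\|E\|=\max_p\dim H_*(E;\F_p)$. This is at most the number of cells of $E$, and it is positive unless $E\simeq0$.

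\begin{definition}
Let $\cC$ be a pointed category with finite coproducts. A functor $F\colon\cC\to\Spf$ has \emph{subexponential growth} if
\[
\limsup_{m\to\infty}\|F(Z^{\vee m})\|^{1/m}<2\qquad\text{for every }Z\in\cC.
\]
\end{definition}

By \eqref{split}, a functor $\cC\to\Spf$ of finite degree has subexponential growth. We prove a converse. Let $\langle Z\rangle\subseteq\cC$ be the full subcategory of retracts of finite wedges of copies of $Z$.

\begin{lemma}\label{local}
A functor of subexponential growth has finite degree on each $\langle Z\rangle$.
\end{lemma}

\begin{proof}
If $\cre_kF(Z,\dots,Z)\not\simeq0$, then $\|F(Z^{\vee 2k})\|\ge\binom{2k}{k}$ by \eqref{split}. Since $\binom{2k}{k}^{1/2k}$ tends to $2$, this happens only for $k\le d$, say. By \eqref{split} again, $\cre_{d+1}F(Z^{\vee m},\dots,Z^{\vee m})$ is a wedge of spectra $\cre_kF(Z,\dots,Z)$ with $k>d$. So $\cre_{d+1}F$ vanishes on $\langle Z\rangle$.
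\end{proof}

A priori the degree depends on $Z$. Excision shows that it is bounded.

\begin{theorem}\label{polya}
Let $F\colon\cC\to\Spf$ have subexponential growth.
\begin{enumerate}
\item If $\cC$ is stable and is generated by one object as a thick subcategory, then $F$ is $n$-excisive for some $n$.
\item If $\cC=\Sf$, then $F\circ\Sigma^2$ is $n$-excisive for some $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1) let $\cD=\cC$, and let $E$ be a generator. In case (2) let $\cD$ be the full subcategory of double suspensions, and let $E=S^2$. Call a cofiber sequence \emph{good} if it is the double suspension of a cofiber sequence in $\cC$. Every object of $\cD$ can be reached from $*$ and $E$ in finitely many steps of the following kinds: passing to a retract, and passing from two terms of a good cofiber sequence to the third. In case (2) one uses the sequences $S^i\to*\to S^{i+1}$ and the collapse onto a top cell.

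Choose $n\ge 0$ such that $F$ has degree at most $n$ on $\langle E\rangle$. By Proposition~\ref{cube} it suffices to show that $F$ has degree at most $n$ on $\cD$. Given $Z_0,\dots,Z_n\in\cD$, let $Z$ be the wedge of $E$ and of all the objects used to reach the $Z_i$, including the $Z_i$ themselves. Let $d\ge n$ be minimal such that $F$ has degree at most $d$ on $\langle Z\rangle$. It exists by Lemma~\ref{local}.

Suppose that $d>n$, and let $L$ be the restriction of $\cre_dF$ to $\langle Z\rangle^d$. Then $L\not\simeq0$ and $L(E,\dots,E)\simeq0$. In each variable, $L$ is reduced, has degree at most $1$, and has finite values. By Proposition~\ref{cube}, it takes the good cofiber sequences that were used to fiber sequences. It also preserves wedges and retracts. So if $L$ vanishes when one variable is $E$, with the others fixed, then it vanishes when that variable is any object of $\langle Z\rangle$. Applying this to one variable after another gives $L\simeq0$, a contradiction. Hence $d=n$, and $\cre_{n+1}F(Z_0,\dots,Z_n)\simeq0$.
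\end{proof}

\begin{remark}
The constant $2$ cannot be increased. The functor $X\mapsto\Sigma^\infty H_0(X;\F_2)$, where the homology group is regarded as a pointed set, preserves finite spectra. It takes $\bS^{\vee m}$ to a wedge of $2^m-1$ spheres, and it is not $n$-excisive for any $n$.
\end{remark}

\section{Finite spectra with a group action}\label{actions}

Let $G$ be a finite group. In this section $H^*$ denotes cohomology with coefficients in $\F_p$. We write $\cP$ for the total reduced power, or the total Steenrod square if $p=2$.

\begin{definition}
A $G$-spectrum is \emph{perfect} if it lies in the thick subcategory $\Perf(G)$ generated by $\Sigma^\infty_+G$. Equivalently, it is a retract of a $G$-spectrum with finitely many free cells.
\end{definition}

If $A$ is perfect, then $A_{hK}$ is finite for every subgroup $K$, and $(A\wedge B)^{tG}\simeq0$ for every $G$-spectrum $B$. Both statements are checked on the generator.

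We need two theorems from group cohomology. Serre's theorem \cite[\S2]{Serre} says that a nonzero homogeneous ideal of $\F_p[u_1,\dots,u_r]$ which is stable under the substitution $u_i\mapsto u_i+u_i^p$ contains a product of nonzero linear forms. Chouinard's theorem \cite{Cho} says that an $\F_pG$-module is projective if its restrictions to all elementary abelian $p$-subgroups are projective.

\begin{proposition}\label{detect}
Let $A$ be a $G$-spectrum whose underlying spectrum is finite. Suppose that $H^*(A_{hC})$ is finite-dimensional for every prime $p$ and every subgroup $C$ of order $p$. Then $A$ is perfect.
\end{proposition}

\begin{proof}
We first show that $M=H^*(A_{hE})$ is finite-dimensional for every elementary abelian $p$-subgroup $E$. We argue by induction on the rank, which we may assume to be at least $2$. A nontrivial complex character $\chi$ of $E$ has an Euler class $u_\chi\in H^2(E)$. These classes are the nonzero linear forms of a polynomial subalgebra $P\subseteq H^*(E)$, and $M$ is a finitely generated $P$-module. The unit circle of $\chi$ is a finite $E$-complex with isotropy group $\ker\chi$. By the Gysin sequence and induction, the kernel and cokernel of $u_\chi\colon M\to M$ are finite-dimensional.

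Thus $M$ has Krull dimension at most $1$, and its annihilator $\mathfrak a\subseteq P$ is nonzero. The Cartan formula shows, by induction on the degree of the operation, that $\mathfrak a$ is stable under $\cP$. Since $\cP(u_\chi)=u_\chi+u_\chi^p$, Serre's theorem gives a product of classes $u_\chi$ which annihilates $M$. Each factor has finite-dimensional kernel, so $M$ is finite-dimensional.

Now choose $d$ at least the dimension of $A$. Killing homotopy groups with free cells gives a cofiber sequence of $G$-spectra
\[
A'\to A\to A'',
\]
where $A'$ has finitely many free cells, all of dimension at most $d$, and $A''$ is $d$-connected. The integral homology of $A''$ is a single $\Z G$-module $N$, in degree $d+1$. It embeds in $H_d(A';\Z)$, so it is a finitely generated free abelian group. By the first step, $H_i(E;N/p)=0$ for large $i$ and every elementary abelian $p$-subgroup $E$. So $N/p$ is free over each $\F_pE$, and it is projective over $\F_pG$ by Chouinard's theorem. As this holds for all $p$, the module $N$ is projective over $\Z G$; see \cite[VI.8]{Brown}.

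An idempotent matrix over $\Z G$ with image $N$ splits a retract $Q$ off a finite wedge of copies of $\Sigma^{d+1}\Sigma^\infty_+G$. Since $\pi_{d+1}A''=N$, there is an equivariant map $Q\to A''$ which induces an isomorphism on homology. It is an equivalence, so $A''$ and $A$ are perfect.
\end{proof}

\begin{proposition}\label{norm}
Let $A$ be a $\Sigma_p$-spectrum whose underlying spectrum is finite. Suppose that the norm map $A_{h\Sigma_p}\to A^{h\Sigma_p}$ factors through a finite spectrum. Then $H^*(A_{hC})$ is finite-dimensional for each subgroup $C$ of order $p$.
\end{proposition}

\begin{proof}
Put $G=\Sigma_p$ and $M=H^*(A_{hG})$. Let $A_{hG}\to K\to A^{hG}$ be the given factorization, and let $Q$ be the fiber of the first map. Then $Q$ is bounded below, and $M\to H^*(Q)$ is injective in large degrees.

Let $V$ be the reduced complex permutation representation of $G$, and let $u\in H^{2p-2}(G)$ be its Euler class. The restriction of $V$ to $C$ is the sum of the nontrivial characters. So $u$ restricts to $-t^{p-1}$, where $t\in H^2(C)$ is a generator. Restriction to $C$ is injective on $H^*(G)$, and hence $\cP$ multiplies the Thom class of $V$ by
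\[
w=(1-u)^{p-1}.
\]
The isotropy groups of the spheres $S(jV)$ have order prime to $p$. By the Gysin sequence, $u$ acts bijectively on $M$ in large degrees. Fix $d$ such that, for all $i\ge d$, the map $u\colon M^i\to M^{i+2p-2}$ is bijective and $M^i\to H^i(Q)$ is injective. Then $M^{\ge d}$ is a finitely generated free $\F_p[u]$-module. We claim that it is zero.

For $j\ge1$ consider the fiber sequence
\[
A_{(p)}\wedge S^{-jV}\to A_{(p)}\to B_j=A_{(p)}\wedge D(S(jV)_+),
\]
where $D$ is Spanier--Whitehead duality. The norm map of $B_j$ is an equivalence, because $B_j$ is built from finitely many $p$-local spectra induced from subgroups of order prime to $p$. By naturality of the norm, the map $A_{hG}\to(B_j)_{hG}$ factors through $K$. So $Q\to(A_{(p)})_{hG}$ lifts to $(A_{(p)}\wedge S^{-jV})_{hG}$. The cohomology of the latter is $M\cdot U_j$, where the Thom class $U_j$ has degree $-j(2p-2)$. We obtain a factorization
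\[
M\xrightarrow{\ m\,\mapsto\,u^jm\,U_j\ }M\cdot U_j\xrightarrow{\ \psi_j\ }H^*(Q)
\]
of $M\to H^*(Q)$, compatible with Steenrod operations. The first map is bijective in degrees at least $d$. Hence $\psi_j$ is injective in these degrees.

Suppose that $y\in M^{\ge d}$ is homogeneous and nonzero. For all large $j$ we have $\psi_j(yU_j)=0$, because $Q$ is bounded below. Then $\psi_j$ kills each homogeneous component of
\[
\cP(yU_j)=\cP(y)\,w^{-j}\,U_j .
\]
So only finitely many components are nonzero. In other words, the formal series $\cP(y)w^{-j}$ is an element of $M^{\ge d}$. It follows that $\cP(y)$ is an element of $M^{\ge d}$ which is divisible by $w^j$ for all large $j$. It is nonzero, since its lowest component is $y$. This is impossible in a free $\F_p[u]$-module, and the claim follows.

It remains to pass to $M'=H^*(A_{hC})$. The Weyl group $\F_p^\times$ of $C$ acts on $M'$. By the double coset formula, the composite $M'\to M\to M'$ of transfer and restriction is the sum over the Weyl group, plus terms which factor through $H^*(A)$. So $M'$ has no nonzero invariants in large degrees. But each $(M')^i$ is a sum of characters of $\F_p^\times$. Multiplication by $t$ is injective in large degrees, by the Gysin sequence, and it twists these characters by a faithful one. Therefore $M'$ vanishes in large degrees.
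\end{proof}

\section{The classification}\label{classification}

We can now determine the polynomial functors which preserve finite spectra.

\begin{theorem}\label{splitting}
Let $F\colon\Spf\to\Spf$ be $n$-excisive. Then each derivative $\partial_kF$ is a perfect $\Sigma_k$-spectrum, and $F\simeq\bigvee_{k=0}^n\lambda_k\partial_kF$.
\end{theorem}

\begin{proof}
We use induction on $n$. The case $n=0$ is trivial. The underlying spectrum of $A=\partial_nF$ is a retract of $F(\bS^{\vee n})$, so it is finite. We verify the hypothesis of Proposition~\ref{detect} for a subgroup $C\subseteq\Sigma_n$ of prime order $p$.

If $C$ acts transitively on $\{1,\dots,n\}$, then $n=p$. By Theorem~\ref{square}, the norm map of $A$ factors through the finite spectrum $F(\bS)$. So Proposition~\ref{norm} applies.

Otherwise we may assume that $C\subseteq\Sigma_a\times\Sigma_b$, where $a+b=n$ and $a,b\ge1$. The Taylor tower of $F$ gives a finite filtration of $\cre_2F(X,Y)$, natural in both variables, with quotients
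\[
\bigvee_{\substack{i+j=k\\ i,j\ge1}}(\partial_kF\wedge X^{\wedge i}\wedge Y^{\wedge j})_{h(\Sigma_i\times\Sigma_j)},\qquad k\le n.
\]
Thus $\cre_2F(-,Y)$ is $(n-1)$-excisive, and it has finite values. By induction, its $a$-th derivative $B(Y)$ is a perfect $\Sigma_a$-spectrum. As a functor of $Y$, it has a finite filtration with quotients $(\partial_{a+j}F\wedge Y^{\wedge j})_{h\Sigma_j}$, for $1\le j\le b$.

Let $K\subseteq\Sigma_a$ and $L\subseteq\Sigma_b$ be the projections of $C$. The functor $Y\mapsto B(Y)_{hK}$ has finite values and is $b$-excisive, with top derivative $A_{hK}$. By induction, $A_{hK}$ is a perfect $\Sigma_b$-spectrum. Hence $A_{h(K\times L)}$ is finite. Since $K\times L$ is a $p$-group, the permutation module $\F_p[(K\times L)/C]$ has a finite filtration with trivial quotients. It follows that $H^*(A_{hC};\F_p)$ is finite-dimensional.

So $A$ is perfect, and the Tate spectrum in Theorem~\ref{square} vanishes for all $X$. That theorem now gives $F\simeq P_{n-1}F\vee\lambda_nA$. In particular $P_{n-1}F$ has finite values, and the inductive hypothesis applies to it.
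\end{proof}

The main theorem follows. In it, the direct sum of the categories $\Perf(\Sigma_k)$ is the category of sequences $(A_k)_{k\ge0}$ with almost all terms zero.

\begin{theorem}\label{main}
The functor $(A_k)\mapsto\bigvee_k\lambda_kA_k$ is an equivalence from $\bigoplus_{k\ge0}\Perf(\Sigma_k)$ to the category of all functors $\Spf\to\Spf$ of subexponential growth.
\end{theorem}

\begin{proof}
If $A$ is perfect, then $\lambda_kA$ lies in the thick subcategory generated by $X\mapsto X^{\wedge k}$. So it has finite values and finite degree. Essential surjectivity follows from Theorems~\ref{polya} and~\ref{splitting}.

Each $\lambda_k$ is fully faithful by Theorem~\ref{goodwillie}. It remains to show that $\Nat(X^{\wedge a},X^{\wedge b})\simeq0$ for $a\ne b$. For $a>b$ this is Lemma~\ref{vanishing}(1). The case $a<b$ follows by applying $F\mapsto D\circ F\circ D$, which is an anti-equivalence of the category of endofunctors of $\Spf$ and fixes the smash powers.
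\end{proof}

The splitting extends to other source categories, such as the perfect modules over any ring spectrum.

\begin{theorem}\label{general}
Let $\cC$ be a small stable category which is generated by one object as a thick subcategory. Every functor $F\colon\cC\to\Spf$ of subexponential growth is a finite wedge
\[
F(X)\simeq\bigvee_kL_k(X,\dots,X)_{h\Sigma_k},
\]
where $L_k$ is a symmetric functor of $k$ variables, exact in each variable, and $L_k(X,\dots,X)$ is a perfect $\Sigma_k$-spectrum for every $X$.
\end{theorem}

\begin{proof}
By Theorem~\ref{polya}, $F$ is $n$-excisive for some $n$. Assume that $n\ge1$, and put $L_n=\cre_nF$. The fold map and the diagonal induce natural maps
\[
L_n(X,\dots,X)_{h\Sigma_n}\xrightarrow{\ \iota\ }F(X)\xrightarrow{\ \pi\ }L_n(X,\dots,X)^{h\Sigma_n}.
\]
Fix $X$ and let $F_X\colon\Spf\to\Spf$ be the $n$-excisive functor $K\mapsto F(K\wedge X)$. Then $L_n(X,\dots,X)\simeq\partial_nF_X$ is perfect by Theorem~\ref{splitting}. Moreover, the maps $\iota$ and $\pi$ for $F$ at $X$ are those for $F_X$ at $\bS$.

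The composite $\pi\iota$ depends exactly on the functor. It is an equivalence for the $k$-th smash power if $k<n$, since its source and target vanish. For the $n$-th smash power, both $\iota$ and $\pi$ are equivalences. By Theorem~\ref{splitting}, $F_X$ lies in the thick subcategory generated by these functors. So $\pi\iota$ is an equivalence for $F$, and $\iota$ splits naturally. Its cofiber is $P_{n-1}F$, which therefore has finite values. Conclude by induction on $n$.
\end{proof}

\begin{corollary}\label{several}
Every functor $(\Spf)^r\to\Spf$ of subexponential growth is a finite wedge of functors
\[
(X_1,\dots,X_r)\longmapsto\bigl(A\wedge X_1^{\wedge k_1}\wedge\dots\wedge X_r^{\wedge k_r}\bigr)_{h(\Sigma_{k_1}\times\dots\times\Sigma_{k_r})}
\]
with $A$ perfect over $\Sigma_{k_1}\times\dots\times\Sigma_{k_r}$.
\end{corollary}

\begin{proof}
The object $E=(\bS,\dots,\bS)$ generates $(\Spf)^r$. Expand the functors $L_k$ of Theorem~\ref{general} by multilinearity. Each coefficient $A$ is an equivariant retract of the restriction of $L_k(E,\dots,E)$ to $\Sigma_{k_1}\times\dots\times\Sigma_{k_r}$.
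\end{proof}

Contravariant variables are included by composing with Spanier--Whitehead duality.

\section{Operations on finite spectra}\label{operations}

Let $\chi$ denote the Euler characteristic of a finite spectrum.

\begin{corollary}\label{euler}
If $F\colon\Spf\to\Spf$ has subexponential growth, there is a polynomial $f$ with integer coefficients such that $\chi(F(X))=f(\chi(X))$ for all $X$.
\end{corollary}

\begin{proof}
By Theorem~\ref{main} we may take $F=\lambda_kA$ with $A$ perfect. The integral chains of $A$ form a finite complex of finitely generated projective $\Z\Sigma_k$-modules. By a theorem of Swan \cite{Swan}, these modules become free after tensoring with $\mathbb{Q}$. If $a$ is the alternating sum of their ranks, then $\chi(F(X))=a\,\chi(X)^k$.
\end{proof}

The symmetric square of a pointed finite complex has reduced Euler characteristic $\binom{\chi+1}{2}$. The derived symmetric and exterior squares of a perfect complex of abelian groups give $\binom{\chi+1}{2}$ and $\binom{\chi}{2}$. By Corollary~\ref{euler}, no functor of finite spectra of subexponential growth has these Euler characteristics. The obstruction is already present on wedges of spheres.

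\begin{corollary}\label{nolift}
Let $F$ be a functor from the full subcategory $\langle\bS\rangle\subseteq\Spf$ of finite wedges of spheres to $\Spf$, of subexponential growth. Then $\chi(F(\bS^{\vee m}))$ is a polynomial in $m$ with integer coefficients. In particular, for $k\ge2$ there is no functor $\langle\bS\rangle\to\Spf$ which sends $\bS^{\vee m}$, for every $m$, to a Moore spectrum of $\operatorname{Sym}^k\Z^m$. The same holds for $\Lambda^k\Z^m$.
\end{corollary}

\begin{proof}
By Lemma~\ref{local}, $F$ has degree at most $n$ for some $n$. A functor of degree at most $n$ from an additive category to a stable category extends to an $n$-excisive functor on the stable envelope of the source \cite[\S2.3]{BGMN}. The stable envelope of $\langle\bS\rangle$ is $\Spf$, so Corollary~\ref{euler} applies. The ranks of $\operatorname{Sym}^k\Z^m$ and $\Lambda^k\Z^m$ are polynomials with leading coefficient $1/k!$.
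\end{proof}

For functors of the lattice itself, nothing survives at all. The next statement extends the non-existence of functorial Moore spectra, which follows from \cite{Car}.

\begin{corollary}
Every functor of subexponential growth from an ordinary additive category to $\Spf$ is constant.
\end{corollary}

\begin{proof}
Fix an object $Y$. By Lemma~\ref{local}, the functor $F$ has degree at most some $n$ on $\langle Y\rangle$. The reduction modulo $p$ of the fiber of $F(Y)\to F(0)$ is $\Nat(\Sigma^\infty\Hom(Y,-),F/p)$, computed on $\langle Y\rangle$. This vanishes for all $p$, by Lemmas~\ref{abelian} and~\ref{vanishing} and Theorem~\ref{lin}. The fiber is finite, so it is zero.
\end{proof}

Finally, we consider monoidal structures which are not assumed to be exact in either variable.

\begin{corollary}
Let $\otimes$ be a monoidal structure on $\Spf$ whose underlying functor $\Spf\times\Spf\to\Spf$ has subexponential growth. Then $X\otimes Y$ is naturally equivalent either to $\Sigma^kX\wedge Y$ for some integer $k$, or to $X\vee Y\vee(E\wedge X\wedge Y)$ for some finite spectrum $E$.
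\end{corollary}

\begin{proof}
By Corollary~\ref{several},
\[
X\otimes Y\simeq\bigvee_{i,j}(A_{ij}\wedge X^{\wedge i}\wedge Y^{\wedge j})_{h(\Sigma_i\times\Sigma_j)}.
\]
Localize at a prime $p$, and let $d$ be the largest $i$ for which some $A_{ij}$ is nonzero. Then $-\otimes Y$ has degree at most $d$ for every $Y$. If $Y$ is a wedge of $j$ spheres, the $d$-th derivative $B$ of $-\otimes Y$ has $A_{dj}$ as a retract. So we may choose $Y$ such that $B$ has nonzero mod $p$ homology. The derivative of order $d^2$ of $(-\otimes Y)\otimes Y$ is induced from the $\Sigma_d\wr\Sigma_d$-spectrum $B\wedge B^{\wedge d}$, and is therefore nonzero. By associativity, $d^2\le d$. As $p$ was arbitrary, $A_{ij}\simeq0$ for $i\ge2$, and by symmetry also for $j\ge2$.

Let $U$ be the unit and put $E=A_{11}$. The equivalences $X\otimes U\simeq X\simeq U\otimes X$ give $A_{00}\simeq0$ and
\[
A_{10}\vee(E\wedge U)\simeq\bS\simeq A_{01}\vee(E\wedge U).
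\]
The sphere spectrum is indecomposable. So either $E\wedge U\simeq0$ and $A_{10}\simeq A_{01}\simeq\bS$, or $A_{10}\simeq A_{01}\simeq0$ and $E$ is invertible. An invertible spectrum is a sphere.
\end{proof}

\end{document}
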